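# Inverting and diagonalizing sparse matrices faster than matrix multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a polynomially conditioned $n\times n$ matrix with $\tilde O(n)$ nonzero entries can be inverted to inverse-polynomial accuracy in $\tilde O(n^{2+(\omega-2)/(\omega-1)})$ bit operations. This beats matrix multiplication for every $\omega>2$, which Casacuberta and Kyng left open in finite precision. In the same time we compute all eigenvalues and eigenvectors of a sparse Hermitian matrix, with no assumption on its spectrum. With the current bound $\omega\le 9/4$, the exponent is $2.2$. As a consequence, sparse linear programs can be solved to high accuracy in $O(n^{2.235})$ bit operations, below the current matrix multiplication time.

## 1. Introduction

Throughout, $N\ge n$ bounds the number of nonzero entries of the input matrix. We let $\omega\le3$ be any constant larger than the exponent of matrix multiplication. By OpenAI's recent theorem, any $\omega>9/4$ will do (see [ABZ]). Put
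$$T=n^2N^{(\omega-2)/(\omega-1)}.$$
Then $T<n^\omega$ exactly when $N<n^{\omega-1}$.

### Previous results

In this summary, condition numbers and inverse accuracies are polynomial in $n$.

**One linear system.** Peng and Vempala [PV] solved a sparse system in $o(n^\omega)$ bit operations, and Nie [Nie] improved their bound to $\tilde O(T)$. Kelner [Kel] recently obtained $\tilde O(Nn)$. Running his solver on $n$ right-hand sides costs $\tilde O(Nn^2)$.

**Inversion.** Over finite fields, Eberly et al. [E+] inverted sparse matrices in $o(n^\omega)$ operations. Casacuberta and Kyng [CK] improved the exponent. They called it "a central open question" whether a similar improvement is possible in finite precision, and explained why the extra precision keeps their method from beating $n^\omega$. The best bound I know is the dense one, $\tilde O(n^\omega)$ [DDH].

**Hermitian eigenproblems.** The best bit complexity I know is $\tilde O(n^\omega)$ [BGKS, Sha, Sob], even for sparse matrices and even for the eigenvalues alone.

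**Linear programming.** With $n$ variables and $\Theta(n)$ constraints, the best bound I know is the current matrix multiplication time [CLS, vdB, GPV]. Ghadiri, Peng and Vempala [GPV, §4.4] beat matrix multiplication for sparse programs only when $\omega>2.5$. Ghadiri [Gha] proposed two conjectures on Hankel matrices that would give such an improvement for sparse programs.

### New results

The notation $\tilde O$ hides fixed powers of $\log(n\kappa R/\varepsilon)$, omitting whichever of $\kappa,R$ does not occur. Inputs and outputs are binary fixed-point numbers with $\tilde O(1)$ bits. Unmarked norms are Euclidean or spectral. Each algorithm succeeds with probability at least $1-\varepsilon$, where $0<\varepsilon<1/2$.

**Theorem 1 (inversion).** Let $A\in\mathbb C^{n\times n}$ have at most $N$ nonzero entries, with $\|A\|\le1$ and $\|A^{-1}\|\le\kappa$ for a given $\kappa$. Let $B\in\mathbb C^{n\times n}$ be any matrix with $\|B\|\le1$. In $\tilde O(T)$ bit operations one can compute $X$ with $\|X-A^{-1}B\|\le\varepsilon$.

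**Theorem 2 (diagonalization).** Let $A\in\mathbb C^{n\times n}$ be Hermitian with at most $N$ nonzero entries and $\|A\|\le1$. In $\tilde O(T)$ bit operations one can compute a real diagonal $\Lambda$ and a matrix $\tilde U$ such that, for some unitary $U$,
$$\|\tilde U-U\|\le\varepsilon,\qquad \|A-U\Lambda U^*\|\le\varepsilon .$$

**Theorem 3 (linear programming).** Consider $\min\{c^\top x: Ax=b,\ x\ge0\}$, where $A\in\mathbb R^{d\times n}$ has $\tilde O(n)$ nonzero entries and $d\le n$. Suppose a given integer $R\ge1$ bounds the absolute values of the entries of $A,b,c$ and of some optimal solution. In $\tilde O(n^{2.2343})$ bit operations one can compute $x\ge0$ with
$$c^\top x\le \mathrm{OPT}+\varepsilon,\qquad \|Ax-b\|_1\le\varepsilon .$$

For $N=\tilde O(n)$ and polynomially bounded parameters, the comparison is as follows.

| Problem | Previous bound | This paper |
|---|---|---|
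| Inverse, or $n$ right-hand sides | $n^{2.25+o(1)}$ | $n^{2.2+o(1)}$ |
| Hermitian eigenvalues and eigenvectors | $n^{2.25+o(1)}$ | $n^{2.2+o(1)}$ |
| Linear programming | $n^{2.25+o(1)}$ | $O(n^{2.235})$ |

Theorems 1 and 2 beat $n^\omega$ for every $\omega>2$. The gain in Theorem 3 is relative to the current bounds for square and rectangular multiplication. We do not obtain the further saving from rectangular multiplication that [CK] achieve over finite fields.

### The idea

Chen, Epperly, Meyer, Musco and Rao [C+], building on [MMM], analyze low-rank approximation by the following principle. A narrow starting block run for $t$ Krylov steps *simulates* a block $t$ times as wide. The simulation loses only a factor $2^{\tilde O(t)}$ in conditioning, whatever the width.

We use a similar conditioning bound (Lemma 5), and we compress computations in a way that resembles this simulation. A block with $n/t$ columns and $\tilde O(t)$-bit entries has $\tilde O(n^2)$ bits, which is the size of the output we want. We construct one such block from which sparse multiplications generate all $n$ columns of $A^{-1}B$. A similar block generates bases of $\tilde O(t)$ invariant subspaces at once.

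In both cases the block has the form $q(H)^{-1}W$, for a sparse Hermitian $H$ and a polynomial $q$ of degree $\tilde O(t)$. A block Krylov solver already needs $\tilde O(t)$ bits of precision, so inverting $q(H)$ costs it no more than inverting $H$. We never form an $n\times n$ dense product at high precision, which was the obstacle in [CK].

## 2. Preliminaries

If $N\ge n^{\omega-1}$, Theorems 1 and 2 follow from the dense algorithms. Otherwise set
$$t=2\lceil n/N^{1/(\omega-1)}\rceil,\qquad k=\lceil n/t\rceil .$$
Then $t$ is even, $tk=\Theta(n)$, and $Nnt+t^2k^\omega=O(T)$.

Call a fixed-point number *short* if it has $\tilde O(1)$ bits and *long* if it has $\tilde O(t)$ bits. A *block* is an $n\times\tilde O(k)$ matrix with long entries. A budget of $\tilde O(T)$ bit operations pays for:

- $\tilde O(t)$ exact multiplications of a block by a matrix with $\tilde O(N)$ short nonzero entries;
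- $\tilde O(t)$ products of matrices of order $\tilde O(k)$ with long entries;
- $\tilde O(n^2)$ scalar operations on long numbers.

Every bound written $2^{\pm\tilde O(\cdot)}$ below can be computed in advance from the input parameters. We use five known results.

**(F1) Minami's estimate** [Min, GV]. Let $H_0$ be an $n\times n$ Hermitian matrix, and let $D$ be diagonal with independent entries uniform on $[-\eta,\eta]$. For each interval $I$, the probability that $H_0+D$ has at least two eigenvalues in $I$ is $O((n|I|/\eta)^2)$.

**(F2) Sparse embeddings** [NN, Coh]. There is a random real $n\times s$ matrix $G$, with $s=O(k\log(k/\delta))$ and $O(\log(k/\delta))$ nonzero entries per row, with the following property. For each fixed subspace of $\mathbb R^n$ of dimension at most $2k$, with probability at least $1-\delta$, all its vectors satisfy $\frac34\|u\|^2\le\|G^\top u\|^2\le\frac54\|u\|^2$. The nonzero entries are equally scaled random signs in random positions.

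**(F3) Dense inversion** [DDH]. Suppose $M$ is $r\times r$, has $p$-bit entries, and satisfies $\|M\|,\|M^{-1}\|\le2^p$. Then $M^{-1}$ can be computed to error $2^{-p}$ in $r^\omega p\cdot\operatorname{polylog}(rp)$ bit operations.

**(F4) Dense diagonalization** [BGKS, Sha]. Let $M$ be $r\times r$ Hermitian with $\|M\|=O(1)$. In $r^\omega\operatorname{polylog}(r/\delta)$ bit operations, with probability at least $1-\delta$, one can compute a real diagonal $D$ and a matrix within $\delta$ of a unitary $V$, where $\|M-VDV^*\|\le\delta$.

**(F5) Rectangular multiplication** [ABZ, Theorem 1.2, following Uznański]. For $1/2\le a\le1$, the exponent of multiplying an $n\times n^a$ matrix by an $n^a\times n$ matrix is at most $1+a+1/(4a)$, over every field. We need this only for Theorem 3.

Call a pair $(H,G)$ *prepared* if the following hold.

1. $H$ is Hermitian with $O(N)$ short nonzero entries, and $\|H\|\le1/2$.
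2. The eigenvalues of $H$ are pairwise at least $\Delta$ apart, where $\Delta=2^{-\tilde O(1)}\le1/4$ is a known power of two.
3. $G$ is a real $n\times s$ matrix, with $s=\tilde O(k)$ and $\tilde O(1)$ short nonzero entries per row.
4. Every $u$ in the span of at most $k$ eigenvectors with consecutive eigenvalues satisfies
$$\tfrac12\|u\|^2\le\|G^\top u\|^2\le2\|u\|^2. \tag{1}$$

Summing (1) over an eigenbasis gives $\|G\|^2\le\|G\|_F^2\le 2n$.

**Lemma 4.** Let $H_0$ be Hermitian with $O(N)$ short nonzero entries and $\|H_0\|\le1/4$. Let $\eta=2^{-\tilde O(1)}\le1/4$. In $\tilde O(N)$ bit operations we can sample a pair $(H,G)$, with $\|H-H_0\|\le\eta$, that is prepared with probability at least $1-\varepsilon/4$.

*Proof.* We may assume that $\eta$ is a power of two. Take $D$ as in (F1). Cover $[-1,1]$ by $O(1/\Delta)$ intervals of length $4\Delta$, so that any two points closer than $2\Delta$ share an interval. The probability that $H_0+D$ has a gap below $2\Delta$ is then $O(n^2\Delta/\eta^2)$. This is at most $\varepsilon/8$ for a suitable $\Delta=2^{-\tilde O(1)}$.

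Obtain $H$ by truncating the entries of $D$ toward zero, to accuracy $\Delta/2$. By Weyl's inequality its gaps are at least $\Delta$.

For each of the at most $n$ runs of $k$ consecutive eigenvectors, apply (F2) with $\delta=\varepsilon/(8n)$ to the real span of their real and imaginary parts. Rounding the nonzero entries of $G$ to short numbers leaves (1) valid. ∎

## 3. Inverting a polynomial of a sparse matrix

In this section $(H,G)$ is prepared, and everything is deterministic.

### 3.1 Conditioning of the Krylov matrix

The next lemma is a version of the singular value bounds in [PV, Nie, C+]. Allowing a polylogarithmic surplus of columns gives a short proof for a sparse starting block.

**Lemma 5.** There is an explicit $m=\tilde O(t)$ such that every unit vector $x\in\mathbb C^n$ satisfies
$$\max_{0\le j<m}\|G^\top H^jx\|\ge2^{-\tilde O(t)}.$$

*Proof.* For a half-open interval $I$, let $3I$ be the concentric half-open interval three times as long. Starting from $[-1,1)$, repeatedly bisect every interval $I$ for which $3I$ contains more than $k$ eigenvalues.

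At a given depth, each eigenvalue lies in at most three tripled intervals. So at most $3n/k\le3t$ intervals are bisected at each depth. A bisected interval has $3|I|>\Delta$, so bisections occur at no more than $D=\lceil\log_2(6/\Delta)\rceil$ depths.

We obtain a partition into $J\le1+3tD$ intervals $I_j$, with centers $a_j$ and radii $r_j\ge\Delta/12$. Each $3I_j$ contains at most $k$ eigenvalues. Put
$$L=\lceil\log_5(4n)\rceil,\qquad f_j(z)=(z-a_j)^2+r_j^2,\qquad h=\prod_{j=1}^J f_j^L,\qquad y=h(H)x .$$
Then $\|y\|\ge(\Delta/12)^{2LJ}$. The component of $y$ along some eigenvector has magnitude at least $\|y\|/\sqrt n$. Let $I_j$ contain the corresponding eigenvalue.

The function $\varphi=(2r_j^2/f_j)^L$ is at least $1$ on $I_j$ and at most $5^{-L}$ outside $3I_j$. Write $\varphi(H)y=u+e$, where $u$ is the spectral component belonging to $3I_j$. Then $\|u\|\ge\|y\|/\sqrt n$ and $\|e\|\le\|y\|/(4n)$. By (1),
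$$\|G^\top\varphi(H)y\|\ge\frac{\|y\|}{\sqrt{2n}}-\frac{\sqrt{2n}\,\|y\|}{4n}=\frac{\|y\|}{\sqrt{8n}} .$$

Now $\varphi(H)y=(\varphi h)(H)x$, and $\varphi h$ is a polynomial of degree $2L(J-1)<m:=6LtD+1$. The absolute values of its coefficients sum to at most $5^{LJ}$. Hence the maximum in the statement is at least
$$5^{-LJ}(\Delta/12)^{2LJ}/\sqrt{8n}=2^{-\tilde O(t)}. \qquad∎$$

### 3.2 Product trees

Call a polynomial *small* if it has degree $\tilde O(1)$ and short coefficients.

**Lemma 6.** Let $f_1,\dots,f_m$ be small, with $m=\tilde O(t)$, and put $\hat f_a=\prod_{b\ne a}f_b$. Given blocks $W,W_1,\dots,W_m$, we can compute all the blocks $\hat f_a(H)W$ and the block $\sum_a\hat f_a(H)W_a$ exactly in $\tilde O(T)$ bit operations.

*Proof.* Split the indices into two halves. For the first task, apply the factors of each half to $W$, and recurse on the other half with the result. For the second task, recurse on both halves, apply the factors of the opposite half to each result, and add.

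Each task uses $O(m\log m)$ applications of a factor $f_a(H)$ to a block. Any chain of dependencies contains at most $m$ applications, each adding $\tilde O(1)$ bits. So all entries remain long. ∎

### 3.3 A structured solver

Let $\mathcal I$ be a set of consecutive positive integers. Let $\Gamma$ be a vertical stack of matrices $\Gamma_a\in\mathbb C^{s\times2s}$, $a\in\mathcal I$. Define a Hermitian block matrix by
$$\mathcal L(\Gamma)_{ab}=\frac{\Gamma_aJ\Gamma_b^*}{a+b},\qquad J=\begin{pmatrix}0&I_s\\ I_s&0\end{pmatrix}.$$
The following lemma uses the Schur complement recursion of Morf and of Bitmead and Anderson, with explicit generators as in Cardinal's variant (see [Pan]). A finite-precision analogue for block Hankel matrices appears in [PV].

**Lemma 7.** Let $\mathcal I=\{1,\dots,m\}$ with $m=\tilde O(t)$. Suppose $\Gamma$ has long entries and $M=\mathcal L(\Gamma)\succeq2^{-\tilde O(t)}I$. Let $V$ have $\tilde O(k)$ columns and long entries. Then $M^{-1}V$ can be computed to any prescribed error $2^{-\tilde O(t)}$ in $\tilde O(T)$ bit operations.

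*Proof.* **Multiplication.** We have
$$(\mathcal L(\Gamma)V)_a=\Gamma_aJ\sum_b\frac{\Gamma_b^*V_b}{a+b}.$$
Thus multiplying by $\mathcal L(\Gamma)$, or by a block submatrix of it, to long precision costs
$$\tilde O\big(t(|\mathcal I|k^\omega+|\mathcal I|^2k^2)\big). \tag{2}$$

**Identities.** Put $D=\operatorname{diag}(aI_s)_{a\in\mathcal I}$. Then $\mathcal L(\Gamma)$ is the unique solution $M$ of $DM+MD=\Gamma J\Gamma^*$. Multiplying on both sides by $M^{-1}$ gives
$$M^{-1}=\mathcal L(M^{-1}\Gamma). \tag{3}$$
Also $\mathcal L(\Gamma)=\int_0^\infty e^{-uD}\Gamma J\Gamma^*e^{-uD}\,du$, so
$$\|\mathcal L(\Gamma)-\mathcal L(\Gamma')\|\le\|\Gamma-\Gamma'\|\,(\|\Gamma\|+\|\Gamma'\|). \tag{4}$$
By (2)–(4), it suffices to approximate $M^{-1}\Gamma$.

Split $\mathcal I$ in half. Then $M_{11}=\mathcal L(\Gamma_{(1)})$, where $\Gamma_{(1)},\Gamma_{(2)}$ are the two halves of $\Gamma$. Let $S=M_{22}-M_{21}M_{11}^{-1}M_{12}$. Block elimination and (3) give
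$$\begin{gathered}X_1=M_{11}^{-1}\Gamma_{(1)},\qquad \Gamma_S=\Gamma_{(2)}-M_{21}X_1,\qquad X_S=S^{-1}\Gamma_S,\\ M^{-1}\Gamma=\begin{pmatrix}X_1-\mathcal L(X_1)M_{12}X_S\\ X_S\end{pmatrix}.\end{gathered} \tag{5}$$
The lower right block of (3) says that $S^{-1}=\mathcal L(X_S)$. Applying (3) to $S^{-1}$ gives $S=\mathcal L(\Gamma_S)$.

Hence (5) consists of two recursive calls and three multiplications of type (2). When $|\mathcal I|=1$ we use (F3).

**Precision.** Say that a call has parameters $(\mu,\gamma,p)$, with $\mu,\gamma\ge2$, if its input satisfies
$$\mu^{-1}I\preceq\mathcal L(\Gamma)\preceq\mu I,\qquad \|\Gamma\|\le\gamma,$$
and it must return $\mathcal L(\Gamma)^{-1}\Gamma$ to error $2^{-p}$. Each call treats its own input as exact.

Both $M_{11}$ and $S$ inherit the spectral bounds, the latter because $S^{-1}$ is a principal submatrix of $M^{-1}$. Every matrix in (5) has norm $(\mu\gamma)^{O(1)}$, and $\|\Gamma_S\|\le(1+\mu^2)\gamma$.

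Perform each of the constantly many steps in (5), including the recursive calls, with additional error at most $\delta$. Use (4) and the identity $\tilde S^{-1}-S^{-1}=\tilde S^{-1}(S-\tilde S)S^{-1}$, where $\tilde S=\mathcal L(\tilde\Gamma_S)$ comes from the computed generator. They show that, for an absolute constant $C$ and $\delta\le(\mu\gamma)^{-C}$:

- $(2\mu)^{-1}I\preceq\tilde S\preceq2\mu I$ and $\|\tilde\Gamma_S\|\le2\mu^2\gamma$;
- the output error is at most $(\mu\gamma)^C\delta$.

So both recursive calls can use the parameters
$$\big(2\mu,\ 2\mu^2\gamma,\ p+C\log_2(\mu\gamma)\big).$$
Initially $\log\mu$, $\log\gamma$ and $p$ are $\tilde O(t)$. At depth $\ell\le\lceil\log_2m\rceil$, with logarithms to base 2,
$$\log\mu_\ell=\log\mu+\ell,\qquad \log\gamma_\ell\le\log\gamma+3\ell\log\mu_\ell,\qquad p_\ell\le p+C\ell\log(\mu_\ell\gamma_\ell).$$
All three remain $\tilde O(t)$, so we may round to long numbers after each step. Summing (2) and the base cases over the recursion gives $\tilde O(t^2k^\omega+t^3k^2)=\tilde O(T)$. ∎

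### 3.4 The polynomial solver

**Proposition 8.** Let $q$ be a given product of $\tilde O(t)$ small real polynomials, and suppose $F=q(H)\succeq2^{-\tilde O(t)}I$. For any block $W$, we can compute $F^{-1}W$ to any prescribed error $2^{-\tilde O(t)}$ in $\tilde O(T)$ bit operations.

*Proof.* Take $m$ from Lemma 5. Let $f_a(z)=a+\mathrm iz$ for $1\le a\le m$, and set
$$K_a=\hat f_a(H)G,\qquad K=[K_1\ \cdots\ K_m],\qquad \Pi=f_a(H)K_a .$$
The block $\Pi$ does not depend on $a$.

Lagrange interpolation at the points $\mathrm ia$ gives, for $j<m$,
$$z^j=\sum_a(\mathrm ia)^j\,\frac{\hat f_a(z)}{\hat f_a(\mathrm ia)} .$$
Each denominator is a nonzero integer. Hence $\|G^\top H^jx\|\le m^{m+1}\|K^*x\|$. By Lemma 5, $KK^*\succeq\sigma I$ for some $\sigma=2^{-\tilde O(t)}$. The norms of $K$, $F$ and $W$ are at most $2^{\tilde O(t)}$.

Let $C$ be the block matrix with blocks $I_s/(a+b)$. The scalar matrix $(1/(a+b))$ is positive definite, being the Gram matrix of the functions $u^{a-1/2}$ on $[0,1]$. By Cauchy's formula, its inverse has entries
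$$\frac{\prod_l(a+l)(b+l)}{(a+b)\prod_{l\ne a}(a-l)\prod_{l\ne b}(b-l)},$$
each of magnitude at most $(2m)^{2m}$. Thus $2^{-\tilde O(t)}I\preceq C\preceq mI$.

For a power of two $\tau>0$, put
$$M=K^*FK+\tau C,\qquad Q=KC^{-1}K^*\succeq(\sigma/m)I .$$
From $MC^{-1}K^*=K^*(FQ+\tau I)$ we obtain $KM^{-1}K^*=(F+\tau Q^{-1})^{-1}$. Therefore
$$\|KM^{-1}K^*-F^{-1}\|\le\tau\,\|F^{-1}\|^2\,m/\sigma .$$
So some $\tau=2^{-\tilde O(t)}$ makes $KM^{-1}K^*W$ accurate enough. With this choice, $M\succeq\tau C\succeq2^{-\tilde O(t)}I$.

It remains to apply $M^{-1}$. Since $f_a(H)^*+f_b(H)=(a+b)I$ and $F$ commutes with $H$,
$$(a+b)K_a^*FK_b=\Pi^*FK_b+K_a^*F\Pi .$$
Hence $M=\mathcal L(\Gamma)$ with
$$\Gamma_a=\big[\,K_a^*F\Pi+\tfrac\tau2I_s\quad I_s\,\big].$$

The algorithm is as follows.

1. Compute $F\Pi$ by applying the factors to $G$ one at a time.
2. Compute all $K_a^*F\Pi$ and $K_a^*W$, using Lemma 6 with the factors $a-\mathrm iz$ and then multiplying by $G^\top$.
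3. Compute $Y\approx M^{-1}K^*W$ by Lemma 7.
4. Return $KY=\sum_a\hat f_a(H)GY_a$, using Lemma 6.

Each step costs $\tilde O(T)$. Only step 3 is inexact, and step 4 multiplies its error by at most $\|K\|\le2^{\tilde O(t)}$. ∎

## 4. Proof of Theorem 1

Let
$$H_0=\frac14\begin{pmatrix}0&A\\A^*&0\end{pmatrix},\qquad\text{so that}\qquad H_0^{-1}\begin{pmatrix}B/4\\0\end{pmatrix}=\begin{pmatrix}0\\A^{-1}B\end{pmatrix}.$$
We work in dimension $2n$, which changes $T$ by a constant factor. Use Lemma 4 to prepare $(H,G)$ with $\|H-H_0\|\le\varepsilon/(100\kappa^2)$. Then
$$\|H^{-1}\|\le\kappa':=5\kappa,\qquad \|H^{-1}-H_0^{-1}\|\le\varepsilon/5 .$$

Split the right-hand side into $B_1,\dots,B_t$, each with $k$ columns, padding with zeros if needed. Let $\eta$ be the largest power of two not exceeding $\varepsilon/(8t\kappa'^2)$. Define
$$X_j=\sum_{l=j}^t\eta^{\,l-j}H^{-(l-j+1)}B_l\qquad(1\le j\le t).$$
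The first term is $H^{-1}B_j$, and the rest are bounded by a geometric series. Thus
$$\|X_j-H^{-1}B_j\|\le2\eta\kappa'^2\le\varepsilon/(4t). \tag{6}$$
The definition also gives the two identities
$$H^tX_1=W:=\sum_{l=1}^t\eta^{\,l-1}H^{t-l}B_l, \tag{7}$$
$$X_{j+1}=(HX_j-B_j)/\eta. \tag{8}$$
So the single narrow matrix $X_1$ encodes all the solutions.

Compute $W$ exactly by Horner's rule. This takes $t$ sparse multiplications, and $W$ is a block. Since $t$ is even, $H^t\succeq\kappa'^{-t}I$. By (7), Proposition 8 with $q(z)=z^t$ computes $X_1$ to error $\eta^t\varepsilon/(4t)=2^{-\tilde O(t)}$.

Now run (8) exactly, starting from this approximation. This takes $t$ more sparse multiplications on long numbers. Each step multiplies the error by at most $1/\eta$, so every $X_j$ is obtained to error $\varepsilon/(4t)$.

By (6), the concatenated results are within $\varepsilon/2$ of $H^{-1}[B_1\cdots B_t]$. Adding the perturbation error $\varepsilon/5$ and rounding to short numbers leaves a total error below $\varepsilon$. The cost is $\tilde O(T)$. ∎

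## 5. Proof of Theorem 2

We slice the spectrum with rational filters, as eigensolvers such as FEAST do [Pol]. The saving comes from evaluating $\tilde O(t)$ filters with one call to Proposition 8.

Prepare $(H,G)$ with $\|H-A/4\|\le\varepsilon/16$. Let $\gamma$ be the largest power of two not exceeding $\varepsilon\Delta/(8n)$. Choose $\xi$ uniformly among the multiples of $\gamma$ in $[0,\Delta)$. The *grid* is $(\xi+\Delta\mathbb Z)\cap[\xi-1,\xi+1]$.

For each eigenvalue, at most two choices of $\xi$ put a grid point at distance less than $\gamma$ from it. So with probability at least $1-\varepsilon/4$, every eigenvalue $\lambda$ and grid point $c$ satisfy
$$\gamma\le|\lambda-c|\le2 .$$
Assume this holds. For a half-open interval $I$ with endpoints on the grid, let $P_I$ be the spectral projector of $H$ for $I$, and let $n_I$ be its rank.

### Step 1: many projectors at once

**Claim.** Given $\tilde O(t)$ grid intervals $I$ and $\delta=2^{-\tilde O(1)}$, we can compute all the matrices $P_IG$ to error $\delta$ in $\tilde O(T)$ bit operations.

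We use a form of Newman's approximation [New]. For an even integer $L=\tilde O(1)$, let
$$p(z)=\prod_{j=-1}^{\log_2(1/\gamma)}(z+2^{-j})^L,\qquad d(z)=p(z)+p(-z),\qquad \theta(z)=\frac{p(z)}{d(z)} .$$
The polynomials $p$ and $d$ are small. Since $d$ is even and has nonnegative coefficients, $d(z)\ge2p(0)=2^{-\tilde O(1)}$ for all real $z$.

For $z\in[\gamma,2]$, some index $j$ has $z\le2^{-j}\le2z$. This index contributes a factor of at most $3^{-L}$ to $p(-z)/p(z)$. Every other index contributes a factor in $[0,1]$. Since $\theta(-z)=1-\theta(z)$,
$$|\theta(z)-\mathbf 1_{z>0}|\le3^{-L}\qquad(\gamma\le|z|\le2).$$
Hence $P_{[c,c')}$ is within $2\cdot3^{-L}$ of $\theta(H-c)-\theta(H-c')$.

Let $\mathcal C$ be the set of endpoints of the given intervals, and let $q(z)=\prod_{c\in\mathcal C}d(z-c)$. Compute $Z=q(H)^{-1}G$ by Proposition 8. Lemma 6 then gives all the matrices
$$\theta(H-c)G=p(H-c)\prod_{c'\in\mathcal C\setminus\{c\}}d(H-c')\;Z .$$
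The multiplier of $Z$ has norm at most $2^{\tilde O(t)}$, so an error of $2^{-\tilde O(t)}$ in $Z$ suffices. Taking $L=O(\log(n/\delta))$ proves the claim. We round the results to short numbers.

### Step 2: finding the slices

Applying (1) to single eigenvectors gives
$$n_I/2\le\|P_IG\|_F^2\le2n_I .$$
Start from $[\xi-1,\xi+1)$ and proceed one depth at a time. For all current intervals, use Step 1 to compute an estimate $w_I$ within $1/8$ of $\|P_IG\|_F^2$. Bisect $I$ if $|I|>\Delta$ and $w_I>k/4$.

A bisected interval has $n_I\ge k/16$, so at most $16t$ intervals are bisected at each depth. There are $O(\log(1/\Delta))$ depths. The total cost is therefore $\tilde O(T)$, and there are $\tilde O(t)$ final intervals.

Each final interval has $n_I\le k$. Indeed, either $|I|=\Delta$ and $n_I\le1$, or $n_I\le2(k/4+1/8)\le k$.

### Step 3: diagonalizing each slice

Let $\delta$ be a sufficiently small constant times $\varepsilon/n^2$, decreased if necessary so that all calls to (F4) succeed together with probability at least $1-\varepsilon/4$. By Step 1 we know $Y=P_IG$ to error $\delta$ for every final interval $I$. By (1), $Y^*Y$ has $n_I$ eigenvalues in $[1/2,2]$, and its other eigenvalues are zero.

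Apply (F4) to the computed Gram matrix. This gives a real diagonal $D$ and an approximation to a unitary $V$ with $\|Y^*Y-VDV^*\|=O(\delta)$. By Weyl's inequality, exactly $n_I$ entries of $D$ exceed $1/4$. Let $D_+$ and $V_+$ be the corresponding parts, and put
$$Q=YV_+D_+^{-1/2}.$$
The $n_I$ columns of $Q$ lie in the range of $P_I$, and $\|Q^*Q-I\|=O(\delta)$. So the polar factor $Q_0$ of $Q$ is an orthonormal basis of this range, and we can compute it to error $O(\delta)$.

Apply (F4) again, to the resulting approximation of $Q_0^*HQ_0$. We obtain a real diagonal $\Lambda_I$ and an approximation to a unitary $V'$ with
$$\|Q_0^*HQ_0-V'\Lambda_IV'^*\|=O(\delta).$$
Put $U_I=Q_0V'$, which we know to error $O(\delta)$.

The ranges of the $P_I$ are orthogonal and $H$-invariant, and they span $\mathbb C^n$. Hence $U=[U_I]_I$ is exactly unitary, and $\|H-U\operatorname{diag}(\Lambda_I)U^*\|=O(\delta)$. We know $U$ to error $O(n\delta)$. Output this approximation together with $\Lambda=4\operatorname{diag}(\Lambda_I)$. Since $\|A-4H\|\le\varepsilon/4$, the required bounds hold.

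The dense work in this step uses only short numbers. Each slice costs $\tilde O(Nk+tk^\omega)$, so all slices together cost $\tilde O(Nn+t^2k^\omega)=\tilde O(T)$. ∎

## 6. Proof of Theorem 3

We use the robust interior point method of [CLS, vdB], following the presentation in [LV]. The new ingredient is that the largest updates are replaced by calls to Theorem 1. We include the full argument in order to account for precision. Notation in this section is local, and products, quotients and functions of vectors act coordinatewise.

### 6.1 Initialization

Let $M=\lceil6(n+1)R^2/\varepsilon\rceil$. Consider the program
$$\min\ c^\top x+M\mathbf 1^\top(u^++u^-)$$
subject to
$$Ax+u^+-u^-=b,\qquad \mathbf 1^\top x+z=(n+1)R,\qquad x,z,u^\pm\ge0 .$$
Its optimum is at most $\mathrm{OPT}$. A feasible point with duality gap at most $\varepsilon/2$ therefore has $c^\top x\le\mathrm{OPT}+\varepsilon/2$. Since $|c^\top x|$ and $|\mathrm{OPT}|$ are at most $(n+1)R^2$, such a point also has $\|Ax-b\|_1\le\varepsilon/2$.

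Start at
$$x=R\mathbf 1,\qquad z=R,\qquad u^\pm=(\mu_0/M)\mathbf 1+(b-Ax)^\pm,$$
where $(\cdot)^\pm$ denotes the positive and negative parts. Give the first constraints dual multipliers $0$, and give the last constraint the multiplier $-\mu_0/R$. The dual slacks of $x$, $z$ and $u^\pm$ are then $c+(\mu_0/R)\mathbf 1$, $\mu_0/R$ and $M\mathbf 1$. Each product of a variable with its slack differs from $\mu_0$ by at most $\operatorname{poly}(nR/\varepsilon)$, independently of $\mu_0$.

From now on, $A$ is the enlarged constraint matrix, $x\in\mathbb R^\nu$ is the full primal vector, and $s$ is the dual slack. Here $\nu=\Theta(n)$. The matrix $A$ has $\tilde O(n)$ nonzero entries. The columns of $u^+$ and $z$ form an identity matrix, so $AA^\top\succeq I$.

Put
$$\lambda=\lceil10\ln(32\nu)\rceil,\qquad\alpha=\frac1{100\lambda},\qquad v=\frac{xs}\mu-\mathbf 1,\qquad\Phi(v)=\sum_i\cosh(\lambda v_i).$$
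We maintain strict feasibility and the invariant $\Phi(v)\le16\nu$, which implies $\|v\|_\infty\le0.1$. Both hold initially for a large enough $\mu=\mu_0=\operatorname{poly}(nR/\varepsilon)$.

### 6.2 One step

Choose any $\bar x,\bar s,\bar v$ with
$$\|\ln\bar x-\ln x\|_\infty,\quad\|\ln\bar s-\ln s\|_\infty,\quad\lambda\|\bar v-v\|_\infty\ \le\ 0.01 . \tag{9}$$
Put $g=\sinh(\lambda\bar v)$ and $h=-\alpha g/\max(\|g\|,1)$. Solve
$$\mathcal N\begin{pmatrix}\delta_x\\\delta_s\\\delta_y\end{pmatrix}=\begin{pmatrix}\mu h\\0\\0\end{pmatrix},\qquad \mathcal N=\begin{pmatrix}\operatorname{diag}\bar s&\operatorname{diag}\bar x&0\\A&0&0\\0&I&A^\top\end{pmatrix}. \tag{10}$$
Set $x'=x+\delta_x$, $s'=s+\delta_s$ and $\mu'=\mu/(1+\alpha/(10\sqrt\nu))$.

**Lemma 9.** The step preserves strict feasibility and the invariant. Moreover, $\|\delta_x/x\|$, $\|\delta_s/s\|$ and $\|v'-v\|$ are at most $1.2\alpha$.

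*Proof.* The entries of $w=\bar x\bar s/\mu$ are at least $0.88$. The vectors $\sqrt w\,\delta_x/\bar x$ and $\sqrt w\,\delta_s/\bar s$ sum to $h/\sqrt w$. They are orthogonal because $\delta_x^\top\delta_s=0$. Hence
$$\|\delta_x/x\|,\ \|\delta_s/s\|\le e^{0.01}\alpha/0.88\le1.2\alpha,$$
which also gives strict feasibility. Next,
$$x's'=xs+\mu h+(s-\bar s)\delta_x+(x-\bar x)\delta_s+\delta_x\delta_s .$$
The last three terms have total norm at most $1.1\mu(2\cdot0.0101\cdot1.2\alpha+1.44\alpha^2)\le0.03\alpha\mu$. Replacing $\mu$ by $\mu'$ changes $x's'/\mu$ by at most $0.12\alpha$ in norm. Thus
$$v'=v+h+e,\qquad\|e\|\le0.15\alpha .$$

If $\Phi(v)\le8\nu$, then $\Phi(v')\le e^{0.012}\Phi(v)\le16\nu$.

Otherwise $\Phi(\bar v)\ge7\nu$, so $\|g\|\ge(\Phi(\bar v)-\nu)/\sqrt\nu\ge6\sqrt\nu$. By the mean value theorem, $\Phi(v')-\Phi(v)=\lambda\langle g',h+e\rangle$, where $g'=\sinh(\lambda v'')$ and $\lambda\|v''-\bar v\|_\infty\le0.022$. We have $|g_i'-g_i|\le0.03(|g_i|+1)$, so $\|g'-g\|\le0.04\|g\|$. Therefore
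$$\langle g',h+e\rangle\le\alpha\|g\|(-1+0.15+0.04\cdot1.15)<0. \qquad∎$$

After $j_{\max}=\tilde O(\sqrt n)$ steps, the duality gap $x^\top s\le1.1\nu\mu$ is below $\varepsilon/2$.

Let $(x^0,s^0)$ be the initial point. Feasibility gives $(x-x^0)^\top(s-s^0)=0$, so
$$x^\top s^0+s^\top x^0\le2.2\nu\mu_0 .$$
Together with $x_is_i\ge0.9\mu$, this bounds all coordinates of $x$ and $s$ above and below by $2^{\pm\tilde O(1)}$. Block elimination expresses $\mathcal N^{-1}$ in terms of $A$, diagonal scalings and $(A\operatorname{diag}(\bar x/\bar s)A^\top)^{-1}$. Since $AA^\top\succeq I$, at every step
$$\|\mathcal N\|,\ \|\mathcal N^{-1}\|\le2^{\tilde O(1)}. \tag{11}$$

The algorithm chooses short vectors $\bar x,\bar s,\bar v$. The vectors $x$ and $s$ denote the *exact* iterates defined by these choices, and the algorithm stores approximations to them. The solution of (10) depends only on $\bar x,\bar s,\bar v$ and the predetermined value $\mu$. So errors in the stored iterates merely add up. It suffices to solve each system (10) to a suitable error $2^{-\tilde O(1)}$.

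### 6.3 Lazy updates

Let $z^j$ be a computed approximation to $(\ln x,\ln s,\lambda v)$ at step $j$, with Euclidean error at most $0.001$. By Lemma 9, $\|z^{j+1}-z^j\|\le1$. Put $\vartheta=0.001/(1+\lceil\log_2j_{\max}\rceil)$.

To *refresh* a coordinate of $(\bar x,\bar s,\bar v)$ means to reset it so that its error, measured as in (9), is at most $0.001$. At step $0$ refresh every coordinate. At step $j\ge1$, refresh coordinate $i$ if
$$|z_i^j-z_i^{j-2^\ell}|>\vartheta\quad\text{for some }\ell\text{ with }2^\ell\mid j .$$
The time since a coordinate's last refresh splits into at most $2(1+\lceil\log_2j_{\max}\rceil)$ aligned dyadic intervals. None of them triggered a refresh, so the coordinate of $z$ has drifted by at most $0.002$. Hence (9) always holds.

Let $\ell(j)$ be the largest $\ell$ with $2^\ell\mid j$. Step $j$ refreshes at most $\sum_{\ell\le\ell(j)}4^\ell/\vartheta^2=\tilde O(4^{\ell(j)})$ coordinates. Consider a run of at most $2^\ell$ consecutive steps, all with $\ell(j)\le\ell$. The number of rows of $\mathcal N$ and entries of $g$ that change during the run is at most
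$$\sum_{i\le\ell}2^{\ell-i}\,\tilde O(4^i)=\tilde O(4^\ell). \tag{12}$$

### 6.4 Solving the systems

Up to a scalar, the solution of (10) at step $j$ is $\mathcal N_j^{-1}(g_j,0,0)$. A change in $r$ rows has the form $\mathcal N'=\mathcal N+EZ$. Here $E$ consists of $r$ columns of the identity, and $Z$ has at most two nonzero entries per row. Woodbury's identity gives
$$\mathcal N'^{-1}=\mathcal N^{-1}-\mathcal N^{-1}E\,(I+Z\mathcal N^{-1}E)^{-1}Z\mathcal N^{-1}. \tag{13}$$
The inner inverse equals $I-Z\mathcal N'^{-1}E$. By (11), it has norm at most $2^{\tilde O(1)}$. So one use of (13) multiplies a sufficiently small error by at most $2^{\tilde O(1)}$.

Let $\rho=0.932$, and take $\omega$ sufficiently close to $9/4$. There are three kinds of steps.

**(a) $j=0$ or $4^{\ell(j)}>n^\rho$.** Compute $\mathcal N_j^{-1}$ from scratch by Theorem 1, after scaling by a power of two. There are $\tilde O(n^{(1-\rho)/2})$ such steps. Their total cost has exponent arbitrarily close to $2.2+0.034=2.234$.

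**(b) $4^{\ell(j)}=n^a$ with $2/3\le a\le\rho$.** Step $j-2^{\ell(j)}$ is of kind (a) or (b), so its inverse is available. Obtain $\mathcal N_j^{-1}$ from it by (13), where $r=\tilde O(n^a)$ by (12).

For each of the $O(\log n)$ values of $a$, there are $\tilde O(n^{(1-a)/2})$ such steps. By (F3) and (F5), their total cost has exponent at most
$$f(a)=\frac{1-a}2+1+a+\frac1{4a}+o(1).$$
Apart from the $o(1)$ term, $f$ is convex, with $f(2/3)<2.209$ and $f(\rho)<2.23425$.

In steps of kinds (a) and (b), we also compute and store $\mathcal N_j^{-1}(g_j,0,0)$, at cost $\tilde O(n^2)$.

**(c) $4^{\ell(j)}<n^{2/3}$.** Let $j_0$ be the latest step of kind (a) or (b). By (12), only $r=\tilde O(n^{2/3})$ rows of $\mathcal N$ and entries of $g$ have changed since then.

Update the stored vector to $\mathcal N_{j_0}^{-1}(g_j,0,0)$ using $r$ columns of $\mathcal N_{j_0}^{-1}$. Then apply (13) to this one right-hand side. The cost is $\tilde O(nr+r^\omega)=\tilde O(n^{5/3})$ per step, and $\tilde O(n^{13/6})$ in total.

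**Precision and failure probability.** In (b), the predecessor is step $0$ or has a larger value of $\ell$. So every computed solution is separated from a fresh inverse by only $O(\log n)$ uses of (13). The total error amplification is $2^{\tilde O(1)}$, and short numbers suffice throughout.

Run each call to Theorem 1 with fresh randomness and failure probability at most $\varepsilon/(j_{\max}+1)$. With probability at least $1-\varepsilon$ all calls succeed. The stored approximation to the original variables then meets the guarantees of the theorem, by §6.1. The total cost is $\tilde O(n^{2.2343})$. ∎
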